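\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\Z{{\mathbf{Z}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\HH{{\mathcal{H}}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ep{\epsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Inverse Littlewood-Offord theorem for polynomials]{An inverse Littlewood-Offord theorem for polynomials of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
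Let $f$ be a polynomial of fixed degree $d$ in $n$ independent random signs, and suppose that $f$ vanishes with probability $n^{-O(1)}$. We show that, once $n^\ep$ variables have been fixed, $f$ lies in the ideal generated by boundedly many polynomials which have integer coefficients of size $n^{O(1)}$ and which vanish together with probability $n^{-O(1)}$. The same holds for small ball probabilities, and there is a matching converse. The case $d=1$ is the inverse theorem of Tao and Vu, and H.~Nguyen proved a version for $d=2$. The proof combines Nguyen's method of decoupling and pivots with a Taylor expansion over a field of rationals of polynomial height.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $x=(x_1,\dots,x_n)$ be uniformly distributed on $\{-1,1\}^n$. For a polynomial $f$ of degree at most $d$, set
$$\rho(f):=\sup_z\P(f(x)=z).$$
If $f$ is linear with $n$ nonzero coefficients, then Erd\H{o}s \cite{E}, sharpening a bound of Littlewood and Offord, showed that
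$$\rho(f)=O(n^{-1/2}).$$
Analogues in higher degree were obtained in \cite{CTV,C,MNV}. The optimal bound was proved by Kwan and Sauermann \cite{KS2} for $d=2$, and recently by Grebennikov \cite{G} for all $d$.

This paper concerns the inverse problem.

\begin{question}\label{question}
Which polynomials of degree $d$ satisfy $\rho(f)\ge n^{-O(1)}$?
\end{question}

For $d=1$ the answer is due to Tao and Vu \cite{TV}: all but $n^\ep$ coefficients lie in a generalized arithmetic progression (GAP) of bounded rank and polynomial size. Nguyen and Vu \cite{NV} found the optimal size of this progression.

For $d=2$ there is a second source of concentration, since a product vanishes with either factor. Nguyen \cite{N1} proved that these two mechanisms are essentially the only ones. After the coefficient matrix is reduced by boundedly many of its rows and columns, most entries of most rows lie in small GAPs. This gave the first superpolynomial bound for the singularity probability of a random symmetric sign matrix. A small ball version appears in \cite{N2}.

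For $d\ge 3$ only partial results have been available. Nguyen and O'Rourke \cite{NO} proposed that the coefficients of a concentrated multilinear form should again split into an additive and an algebraic part, and proved a weak inverse theorem which sufficed for their work on block matrices. Another line of work \cite{C,KS1,JKSW} finds algebraic structure when $\rho(f)$ is larger than about $1/n$, and Grebennikov and Kwan \cite{GK} treat polynomials in boundedly many linear forms. These results do not describe general polynomials at level $n^{-C}$. Jin, Kwan, Sauermann and Wang \cite[Section 1.1]{JKSW} point out that, beyond the linear case, Nguyen's quadratic theorem is the only result which accounts for both arithmetic and algebraic structure.

We answer Question \ref{question} in every degree. The coefficients may lie in any Euclidean space $\HH$, and no constant depends on its dimension. Thus complex coefficients and systems of polynomials are included.

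\begin{theorem}[Main theorem]\label{theorem:main}
Let $d\ge1$, $C>0$ and $0<\ep<1$. There is a constant $A=A(d,C,\ep)$ such that the following holds for $n\ge A$. Let $f$ be a polynomial of degree at most $d$ with coefficients in $\HH$, let $\beta\ge0$, and assume that
$$\P(\|f(x)\|\le\beta)\ge n^{-C}.$$
Then there are a subcube $Q\subset\{-1,1\}^n$ with at most $n^\ep$ fixed coordinates, and polynomials $g_1,h_1,\dots,g_r,h_r$ with $r\le A$, having the following properties.
\begin{itemize}
\item Each $g_u$ has integer coefficients of size at most $n^A$, each $h_u$ has coefficients in $\HH$, and $\deg g_u+\deg h_u\le d$.
\item At every point of $Q$ we have $\|f-(g_1h_1+\dots+g_rh_r)\|\le n^A\beta$.
\item $\P(g_1(x)=\dots=g_r(x)=0\mid x\in Q)\ge n^{-A}$.
\end{itemize}
\end{theorem}

When $\beta=0$ this is an identity $f=\sum g_uh_u$ on $Q$. The terms with $h_u$ constant form the additive part of $f$, and the others form its algebraic part. Theorem \ref{theorem:cells} below says more: such identities account for the whole zero set of $f$, apart from a set of measure $n^{-C}$. This makes the description two-sided.

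Over finite fields, the corresponding principle is that biased polynomials have low rank \cite{GT,J,M,CM}. It was extended to variables with restricted range by Gowers and Karam \cite{GoK}. The size of the coefficients of the $g_u$ is not an issue there, and it is the main issue here.

Our proof uses an ultraproduct and gives no explicit value of $A$. In particular, we do not obtain an analogue of the optimal exponents of \cite{NV}.

\medskip
{\bf Notation.} We write $[n]=\{1,\dots,n\}$, and $e_1,\dots,e_n$ for the standard basis. For $i=(i_1,\dots,i_d)$ and $J\subset[d]$ we put $i_J=(i_j)_{j\in J}$ and $J^c=[d]\setminus J$. The height of a fraction $p/q$ in lowest terms is $\max(|p|,|q|)$. Implied constants may depend on $d,C,\ep$ and on the law of the variables.

\section{The approach}\label{section:approach}

For distinct $i_1,\dots,i_d$, let $a(i)=a(i_1,\dots,i_d)$ be the coefficient of $x_{i_1}\cdots x_{i_d}$ in $f$. Define the multilinear map
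\begin{equation}\label{eqn:T}
T(y^1,\dots,y^d):=\sum_{i_1,\dots,i_d\text{ distinct}}a(i)\,y^1_{i_1}\cdots y^d_{i_d}.
\end{equation}

The argument of \cite{N1} decouples a quadratic form into a bilinear one, selects boundedly many pivot rows, and expresses the value of every other row at a random vector through the pivots by Cramer's rule. The coefficients in these expressions are then frozen by pigeonholing. We keep the decoupling and the pivots, but we treat the coefficients as rational functions and differentiate them. There are four steps.

\begin{enumerate}
\item Outside a small set of variables, $T$ concentrates on every lattice of bounded dimension spanned by short vectors.

\item We find a zero of $T$ near which $T$ is a combination of boundedly many pivot values. The Taylor expansion of this relation decomposes $T$.

\item The decomposition has small height on all short vectors, and not only on basis vectors. This forces a common denominator.

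\item We subtract the decomposition from $f$ and induct on the degree.
\end{enumerate}

Step 1 rests on Fourier comparisons in the manner of Hal\'asz \cite{H} and Tao and Vu \cite{TV}. In Step 2, the idea of obtaining a tensor decomposition by differentiating a rational map comes from Cohen and Moshkovitz \cite{CM}.

We now state the outcome of Step 1.

\begin{definition}[Frames]
A \emph{point} is a tuple $p=(p^1,\dots,p^d)$ of vectors in $\Z^n$. Its norm is $\max_j\|p^j\|_1$. A \emph{frame} of length $l$ is a sequence of points $p_1,\dots,p_l$ such that the sets
$$U^j:=\bigcup_{h\le l}\supp(p_h^j),\qquad j\in[d],$$
are pairwise disjoint. Its \emph{support} is $U^1\cup\dots\cup U^d$. For an $l\times d$ array $z=(z_{hj})$ of scalars we write
$$p(z):=\Big(\sum_hz_{h1}p_h^1,\ \dots,\ \sum_hz_{hd}p_h^d\Big).$$
\end{definition}

Given $d,C,\ep$, put
\begin{equation}\label{eqn:parameters}
\gamma:=\frac{\ep}{4d},\qquad C_1:=2^dC+1,\qquad t:=\Big\lfloor\frac{2C_1}{\gamma}\Big\rfloor+1,\qquad m:=\lceil n^\gamma\rceil .
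\end{equation}
Let $\zeta=(\zeta_{hj})$ be a $t\times d$ array of independent random variables, each a sum of $m$ independent steps that equal $1,-1,0$ with probabilities $\frac18,\frac18,\frac34$. Then $|\zeta_{hj}|\le m$, and $\zeta_{hj}$ has characteristic function $(1-\frac12\sin^2(s/2))^m$. By Fourier inversion,
\begin{equation}\label{eqn:atom}
\sup_z\P(\zeta_{hj}=z)\le\frac1{2\pi}\int_{\R}e^{-ms^2/(2\pi^2)}\,ds\le2n^{-\gamma/2}.
\end{equation}

\begin{lemma}[Concentration on all frames]\label{lemma:frames}
Let $x_1,\dots,x_n$ be iid copies of a non-constant real random variable $\xi$, and let $n$ be large in terms of $\xi,d,C,\ep$. Assume that $\deg f\le d$ and $\P(\|f(x)\|\le1)\ge n^{-C}$. Then there is a set $E_0\subset[n]$ of size at most $n^\ep/2$ such that
\begin{equation}\label{eqn:good}
\P\big(\|T(p(\zeta))\|\le n\big)\ge n^{-C_1}
\end{equation}
for every frame $p_1,\dots,p_t$ whose points have norm at most $\log^3n$ and whose support avoids $E_0$.
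\end{lemma}

Section \ref{section:statements} contains examples and the precise structure theorems. Section \ref{section:denominator} proves the lemma behind Step 3, and Section \ref{section:frames} proves Lemma \ref{lemma:frames}. Steps 2 and 3 are carried out in Section \ref{section:coefficients}, and Step 4 in Section \ref{section:completion}.

\section{The inverse Littlewood-Offord problem for polynomials}\label{section:statements}

A symmetric GAP of rank $r$ is a set
$$\{k_1b_1+\dots+k_rb_r:\ k_u\in\Z,\ |k_u|\le N_u\}.$$
We begin with three examples, in which $x$ is uniform on $\{-1,1\}^n$.

\begin{example}[Additive structure]
Suppose that the coefficients of $f$ lie in a symmetric GAP with $r=O(1)$ and $N_u=n^{O(1)}$. Then $f=\sum g_ub_u$, where the $g_u$ are integer polynomials with coefficients of size $n^{O(1)}$. The vector $(g_u(x))_u$ takes $n^{O(1)}$ values, so $\rho(f)\ge n^{-O(1)}$.
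\end{example}

\begin{example}[Algebraic structure]
Let $4\mid n$ and $g=x_1x_2+x_3x_4+\dots+x_{n-1}x_n$. For every polynomial $h$, the product $gh$ vanishes with probability $\Omega(n^{-1/2})$. Thus, from degree three on, the structured factor can be nonlinear, and it can be sparse.
\end{example}

\begin{example}[Exceptional variables are needed]
Take $s$ disjoint blocks of variables, each of even size about $n^{1/s}$, with sums $S_1,\dots,S_s$. Let $f=\sum b_jS_j$, where the $b_j$ are linearly independent over $\Q$. Then $\P(f=0)=\Theta_s(n^{-1/2})$. Unless a whole block is fixed, a representation as in Theorem \ref{theorem:main} with $d=1$ needs $r\ge s$. So $n^\ep$ cannot be replaced by $n^{o(1)}$ while $r$ stays bounded.
\end{example}

Our first result describes the leading coefficients. It holds for any non-constant distribution.

\begin{theorem}[Inverse theorem, leading coefficients]\label{theorem:coefficients}
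Let $\xi$ be a non-constant real random variable, and let $d\ge1$, $C>0$, $0<\ep<1$. There is a constant $A$ such that the following holds for $n\ge A$. Let $x_1,\dots,x_n$ be iid copies of $\xi$, let $\deg f\le d$ and $\beta\ge0$, and assume that
$$\sup_{z\in\HH}\P(\|f(x)-z\|\le\beta)\ge n^{-C}.$$
Then there exist
\begin{itemize}
\item a set $E\subset[n]$ with $|E|\le n^\ep$, and nonempty sets $J_1,\dots,J_r\subset[d]$ with $r\le A$;
\item arrays $k_u:[n]^{J_u}\to\Z$ bounded by $n^A$, and arrays $b_u:[n]^{J_u^c}\to\HH$,
\end{itemize}
such that for all distinct $i_1,\dots,i_d\notin E$,
\begin{equation}\label{eqn:decomposition}
\Big\|a(i)-\sum_{u=1}^rk_u(i_{J_u})\,b_u(i_{J_u^c})\Big\|\le n^A\beta.
\end{equation}
\end{theorem}

If $J_u=[d]$, then $b_u$ is a single element of $\HH$. The sum of all such terms therefore lies in one symmetric GAP of rank $O(1)$ and size $n^{O(1)}$. The proof gives the explicit bound $r\le(2t)^d$.

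\begin{remark}
For $d=2$ and $\beta=0$, average \eqref{eqn:decomposition} with its transpose. We obtain
$$a(i,j)=a'(i,j)+\sum_u\big(k_u(i)b_u(j)+k_u(j)b_u(i)\big)$$
for all distinct $i,j\notin E$, with all $a'(i,j)$ in one such GAP. The theorems of \cite{N1} allow exceptional entries in each row, and give either one GAP for each row or a common set with varying denominators.
\end{remark}

For multilinear forms in independent real variables we obtain a decomposition of the kind proposed in \cite{NO}.

\begin{corollary}[Inverse theorem, multilinear forms]
Let $x^j_i$, for $j\in[d]$ and $i\in[n]$, be iid copies of a non-constant real random variable, and let $n$ be large. Assume that for some polynomial $P$ of degree less than $d$,
$$\P\Big(\Big\|\sum_{i\in[n]^d}a(i)\,x^1_{i_1}\cdots x^d_{i_d}-P(x)\Big\|\le\beta\Big)\ge n^{-C}.$$
Then the conclusion of Theorem \ref{theorem:coefficients} holds for all $i\in([n]\setminus E)^d$.
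\end{corollary}

\begin{proof}
Apply Theorem \ref{theorem:coefficients} in $dn$ variables with $\ep/2$ in place of $\ep$. Use \eqref{eqn:decomposition} for the tuples whose $j$-th index belongs to the $j$-th block of variables.
\end{proof}

We return to random signs and describe the whole level set.

\begin{definition}[Cells]
An \emph{$(A,\ep)$-cell} is a set
$$\Gamma=\{x\in Q_\Gamma:\ g_1(x)=\dots=g_r(x)=0\},$$
given together with the following data: a subcube $Q_\Gamma$ with at most $n^\ep$ fixed coordinates, and $r\le A$ polynomials $g_u$ with integer coefficients of size at most $n^A$. The cell \emph{explains $f$ with error $\beta$} if there are polynomials $h_u$ with $\deg g_u+\deg h_u\le d$ such that $\|f-\sum g_uh_u\|\le\beta$ on $Q_\Gamma$.
\end{definition}

\begin{theorem}[Inverse theorem, level sets]\label{theorem:cells}
Let $d\ge0$, $C>0$ and $0<\ep<1$. There is a constant $A$ such that the following holds for $n\ge A$. For every $f$ of degree at most $d$ and every $\beta\ge0$, there is a family $\mathcal C$ of pairwise disjoint $(A,\ep)$-cells, each explaining $f$ with error $n^A\beta$, such that
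$$\P\Big(\|f(x)\|\le\beta,\ x\notin\bigcup_{\Gamma\in\mathcal C}\Gamma\Big)\le n^{-C}
\qquad\text{and}\qquad
\sum_{\Gamma\in\mathcal C}\P(Q_\Gamma)\le n^A.$$
\end{theorem}

Conversely, a cell which explains $f$ with error $n^A\beta$ is contained in $\{\|f\|\le n^A\beta\}$. Hence
$$\P(\|f\|\le\beta)-n^{-C}\ \le\ \sum_{\Gamma\in\mathcal C}\P(\Gamma)\ \le\ \P(\|f\|\le n^A\beta).$$
In particular, $\P(f=0)\ge n^{-O(1)}$ if and only if cells which explain $f$ exactly, with $A=O(1)$, cover a set of measure $n^{-O(1)}$.

\section{A common denominator lemma}\label{section:denominator}

The lemma of this section is independent of the rest of the paper. It says that an array of rationals has a small common denominator as soon as each of its sums over a small box has a small denominator.

\begin{lemma}\label{lemma:denominator}
Let $q\ge1$, $X\ge2$ and $R\ge q\big((q+1)^q\log_2X+1\big)$. Let $k$ be a rational-valued function on the $q$-tuples of distinct elements of a finite set $\Omega$. Assume that
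$$\sigma(S_1,\dots,S_q):=\sum_{i\in S_1\times\dots\times S_q}k(i)$$
has denominator at most $X$ whenever $S_1,\dots,S_q\subset\Omega$ are pairwise disjoint and of size at most $R$. Then the values of $k$ have a common denominator which is at most $X^{(q+1)^q}$.
\end{lemma}

\begin{proof}
Suppose not. Choose tuples one at a time, each increasing the least common denominator of the chosen values. Stop as soon as this denominator $D$ exceeds $X^{(q+1)^q}$. Each choice at least doubles it, so the set $W$ of all entries of the chosen tuples has size at most $R$.

Place each element of $W$, independently and uniformly, in one of $S_1,\dots,S_q$ or in none of them. Let $D'$ be the denominator of $\sigma(S_1,\dots,S_q)$.

Let $\ell^s$ be a prime power exactly dividing $D$. It divides the denominator of $k(i)$ for some chosen tuple $i$. Fix the placement of $W\setminus\{i_1,\dots,i_q\}$, and consider the $2^q$ placements in which each $i_j$ lies either in $S_j$ or in none of the sets. The alternating sum of the corresponding values of $\sigma$ is $\pm k(i)$. So one of these values has denominator divisible by $\ell^s$, and therefore
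$$\P(\ell^s\mid D')\ge(q+1)^{-q}.$$
Summing over the primes dividing $D$ gives $\E\log D'\ge(q+1)^{-q}\log D>\log X$. This contradicts $D'\le X$.
\end{proof}

\section{Proof of Lemma \ref{lemma:frames}}\label{section:frames}

Put $L:=\log^3n$ and $M:=\lceil n^{2\gamma}\rceil$. Call a frame of length $t$, with points of norm at most $L$, \emph{bad} if it violates \eqref{eqn:good}. A bad frame has nonempty support.

We show that there cannot be $M^d$ bad frames with pairwise disjoint supports. This suffices, because we can take for $E_0$ the union of the supports in a maximal disjoint family of bad frames. Then $|E_0|\le M^ddtL\le n^\ep/2$.

Suppose that $M^d$ such frames exist. Index them by $\nu\in[M]^d$, and let $U_\nu^1,\dots,U_\nu^d$ be the sets attached to the frame $\nu$. All these sets are disjoint, so there is a partition $[n]=V_1\cup\dots\cup V_d$ with $U^j_\nu\subset V_j$ for all $j$ and $\nu$. For $c\in[M]$ put
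$$V_{j,c}:=\bigcup_{\nu:\,\nu_j=c}U_\nu^j .$$
For each $j$, these are disjoint subsets of $V_j$. The point of this indexing is that every choice of one class $V_{j,\nu_j}$ for each $j$ contains a whole bad frame.

\medskip
{\it Decoupling.} Let $x'$ be an independent copy of $x$. For $\omega\in\{0,1\}^d$, let $x^\omega$ agree on $V_j$ with $x$ if $\omega_j=0$, and with $x'$ if $\omega_j=1$. Applying the Cauchy-Schwarz inequality $d$ times, as in \cite{CTV,N1}, we get
$$\P\big(\|f(x^\omega)\|\le1\text{ for all }\omega\big)\ge n^{-2^dC}.$$
The alternating sum $\sum_\omega(-1)^{|\omega|}f(x^\omega)$ kills every monomial that misses some $V_j$. Since $\deg f\le d$, it equals $T(y^1,\dots,y^d)$, where $y^j$ agrees with $x-x'$ on $V_j$ and is zero elsewhere. With $\psi(v):=e^{-\|v\|^2}$, it follows that
\begin{equation}\label{eqn:decoupled}
\E\,\psi(T(y^1,\dots,y^d))\ge e^{-4^d}n^{-2^dC}.
\end{equation}

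\medskip
{\it A comparison principle.} We have $\psi(v)=\E\cos\langle\theta,v\rangle$ for a Gaussian vector $\theta$ in $\HH$ with covariance $2I$. Let $y^1,\dots,y^d$ be any independent symmetric random vectors, and condition on $\theta$ and on all of them except $y^j$. Since $T$ is linear in $y^j$, we see that $\E\,\psi(T(y^1,\dots,y^d))$ is an average of values of the characteristic function of $y^j$. Hence \emph{this expectation does not decrease when $y^j$ is replaced by an independent symmetric vector whose characteristic function is pointwise at least as large}. We use this twice in each coordinate $j$.

\medskip
{\it First replacement.} Let $\varphi(s):=|\E e^{\sqrt{-1}s\xi}|^2\in[0,1]$ and $\varphi_{j,c}(w):=\prod_{i\in V_{j,c}}\varphi(w_i)$. By the AM-GM inequality, the characteristic function of $y^j$ is at most
$$\prod_{c=1}^M\varphi_{j,c}(w)\le\frac1M\sum_{c=1}^M\varphi_{j,c}(w)^M.$$
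Here $\varphi_{j,c}^M$ is the characteristic function of a vector $Y_{j,c}$, the sum of $M$ independent copies of $y^j$ restricted to $V_{j,c}$. Replace each $y^j$ by the uniform mixture of the $Y_{j,c}$. By averaging, there is $\nu\in[M]^d$ such that \eqref{eqn:decoupled} holds with independent vectors $Y_{1,\nu_1},\dots,Y_{d,\nu_d}$ in place of $y^1,\dots,y^d$. Let $p_1,\dots,p_t$ be the bad frame with index $\nu$. Each $p_h^j$ is supported in $V_{j,\nu_j}$.

\medskip
{\it Second replacement.} Let $\xi'$ be an independent copy of $\xi$, and choose $\delta>0$ with $\mu:=\P(|\xi-\xi'|\ge\delta)>0$. Let $\lambda$ be distributed as $\xi-\xi'$ conditioned on this event. Then
$$\varphi(s)=1-2\E\sin^2\frac{s(\xi-\xi')}2\le\exp\Big(-2\mu\,\E\sin^2\frac{\lambda s}2\Big).$$
By Jensen's inequality,
$$\varphi_{j,\nu_j}(w)^M\le\E_\lambda\exp\Big(-2\mu M\sum_{i\in V_{j,\nu_j}}\sin^2\frac{\lambda w_i}2\Big).$$
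The function $|\sin|$ is subadditive and $p_h^j$ is an integer vector with $\|p_h^j\|_1\le L$. So
$$\sin^2\frac{\lambda\langle w,p_h^j\rangle}2\le L^2\sum_{i\in V_{j,\nu_j}}\sin^2\frac{\lambda w_i}2 .$$
For large $n$ we have $2\mu M\ge mtL^2$. Also $e^{-s}\le1-s/2$ for $0\le s\le1$. Therefore
$$\varphi_{j,\nu_j}(w)^M\le\E_\lambda\prod_{h=1}^t\Big(1-\frac12\sin^2\frac{\lambda\langle w,p_h^j\rangle}2\Big)^m.$$
The right side is the characteristic function of $\lambda\sum_h\zeta_{hj}p_h^j$.

Make this replacement for each $j$, using independent copies $\lambda_1,\dots,\lambda_d$ of $\lambda$. As the frame is bad, we arrive at
$$e^{-4^d}n^{-2^dC}\le\E\,\psi\big(\lambda_1\cdots\lambda_d\,T(p(\zeta))\big)\le n^{-C_1}+e^{-\delta^{2d}n^2}.$$
Since $C_1=2^dC+1$, this is false for large $n$. \qed

\section{Proof of Theorem \ref{theorem:coefficients}}\label{section:coefficients}

It is enough to treat $\beta>0$. Indeed, if the hypothesis holds for $\beta=0$, then it holds for every $\beta>0$. There are finitely many choices of $E,r,J_u,k_u$, so one choice works along a sequence $\beta\to0$. For this choice, the arrays $\sum_uk_ub_u$ form a finite-dimensional linear space, which is closed. This gives the case $\beta=0$.

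After translating and rescaling $f$, and increasing $C$ by one in case the supremum is not attained, we may thus assume that $\P(\|f(x)\|\le1)\ge n^{-C}$ and $\beta=1$.

\medskip
{\it Passing to an ultraproduct.} Suppose that the theorem fails for some $\xi,d,C,\ep$. Take a counterexample for each of $A=1,2,\dots$, and form the ultraproduct along a non-principal ultrafilter. We keep the names $n,\HH,T,\zeta,E_0$ for the resulting internal objects, so that $n$ is now an infinite integer. The numbers $d,\gamma,C_1,t$ are standard. Put $\Omega:=[n]\setminus E_0$.

We use two standard facts (see for instance \cite{T}). The first is \L o\'s's theorem, by which Lemmas \ref{lemma:frames} and \ref{lemma:denominator} hold for internal objects. The second is countable saturation: an internal set which is covered by an increasing sequence of internal sets is contained in one of them. To reach a contradiction, it suffices to construct internal data satisfying the conclusion of the theorem with a standard $A$.

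Define
\begin{align*}
F&:=\{z\in{}^*\Q:\ z\text{ has height at most }n^c\text{ for some standard }c\},\\
N&:=\{v\in\HH:\ \|v\|\le n^c\text{ for some standard }c\}.
\end{align*}
Then $F$ is a field of characteristic zero, and $N$ is an $F$-linear subspace of $\HH$. We write $\equiv$ for congruence modulo $N$. \emph{All spans, ranks and linear independence of values of $T$ are taken in the $F$-vector space $\HH/N$.}

Call an internal point \emph{short} if it is supported in $\Omega$ and has norm at most $c\log^2n$ for some standard $c$. All frames below have standard length. Every frame of $t$ short points satisfies \eqref{eqn:good}.

\medskip
{\it Choice of the pivots.} We construct a frame $p_1,\dots,p_t$ of short points. Suppose that $p_1,\dots,p_l$ have been chosen, where $0\le l<t$. For a point $y$ and $\alpha\in\{0,1,\dots,l\}^d$, put
$$T_\alpha(y):=T(w^1,\dots,w^d),\qquad
w^j:=\begin{cases}y^j&\text{if }\alpha_j=0,\\ p^j_{\alpha_j}&\text{if }\alpha_j\ne0.\end{cases}$$
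In particular $T_{(0,\dots,0)}=T$. Let $R_l(y)$ be the dimension of the span of these $(l+1)^d$ values. By multilinearity,
\begin{equation}\label{eqn:invariance}
R_l(y)\text{ is unchanged if an $F$-combination of }p_1^j,\dots,p_l^j\text{ is added to }y^j.
\end{equation}
Among the short points $y$ for which $p_1,\dots,p_l,y$ is a frame, choose $p_{l+1}$ to maximize $R_l(y)$. This is possible because $y=0$ is allowed and $R_l\le t^d$. Denote the maximum by $s_l$.

Let $q_1,\dots,q_w$ be any frame of short points which begins with $p_1,\dots,p_l$. For $z\in F^{w\times d}$, the values $T_\alpha(q(z))$ lie in the finite-dimensional space spanned by the elements $T(q^1_{h_1},\dots,q^d_{h_d})$. Fix a basis of this space. The $T_\alpha(q(z))$, for $\alpha\in\{0,\dots,l\}^d$, then become the columns of a matrix $\mathsf M_l(z)$ with entries in $F[z]$. Each column is homogeneous in $z$, of degree at most $d$.

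\begin{lemma}[The rank is maximal]\label{lemma:rank}
All minors of $\mathsf M_l(z)$ of order $s_l+1$ vanish identically.
\end{lemma}

\begin{proof}
If the entries of $z$ are standard integers, then $q(z)$ is short and $p_1,\dots,p_l,q(z)$ is a frame. So $\mathsf M_l(z)$ has rank at most $s_l$. A polynomial over $F$ which vanishes at all standard integer points is zero.
\end{proof}

\begin{lemma}[A zero of maximal rank]\label{lemma:zero}
There are $l<t$ and an array $z_*\in F^{t\times d}$ such that the point $y_*:=p(z_*)$ satisfies $T(y_*)\equiv0$ and $R_l(y_*)=s_l$.
\end{lemma}

\begin{proof}
Use the frame $p_1,\dots,p_t$, and write $z_1,\dots,z_t$ for the rows of $z$. Fix $l<t$ and set $z_1=\dots=z_l=0$. At $z_{l+1}=(1,\dots,1)$ and $z_{l+2}=\dots=z_t=0$ we have $p(z)=p_{l+1}$. So some minor $\Delta_l(z_{l+1},\dots,z_t)$ of $\mathsf M_l$, of order $s_l$, is nonzero there. (If $s_l=0$, take $\Delta_l=1$.)

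The polynomial $\Delta_l$ is homogeneous of degree at most $dt^d$, and $\Delta_l(z_{l+1},0,\dots,0)$ is not the zero polynomial. All other terms of $\Delta_l$ have smaller degree in $z_{l+1}$. Hence $\Delta_l$ is a nonzero polynomial in $z_{l+1}$ for \emph{every} value of $z_{l+2},\dots,z_t$.

The Schwartz-Zippel lemma says that a nonzero polynomial of degree $D$, in independent variables with atoms of mass at most $\pi_0$, vanishes with probability at most $D\pi_0$. Expose the rows of $\zeta$ in the order $\zeta_t,\dots,\zeta_1$. By \eqref{eqn:atom}, and since $t\gamma/2>C_1$,
$$\P\big(\Delta_l(\zeta_{l+1},\dots,\zeta_t)=0\text{ for all }0\le l<t\big)\le\big(2dt^dn^{-\gamma/2}\big)^t<n^{-C_1}.$$

Comparing with \eqref{eqn:good}, we find an outcome $z_*$ of $\zeta$ for which $\|T(p(z_*))\|\le n$ and some $\Delta_l$ is nonzero. The entries of $z_*$ are integers of size at most $m$, so they lie in $F$. By \eqref{eqn:invariance} we have $R_l(y_*)\ge s_l$, and Lemma \ref{lemma:rank} gives equality.
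\end{proof}

Fix $l$ and $y_*$ as in Lemma \ref{lemma:zero}, and put $s:=s_l$. Choose $\alpha_1,\dots,\alpha_s$ so that the elements $T_{\alpha_u}(y_*)$ are linearly independent. These are our pivots.

\medskip
{\it The Taylor expansion.} Let $\Omega'$ be $\Omega$ with the support of $p_1,\dots,p_t$ removed. Call a point $v$ \emph{admissible} if $v^1,\dots,v^d$ are indicator vectors of pairwise disjoint internal subsets of $\Omega'$, each of size at most $\log^2n$. The admissible points form an internal set $\mathcal A$.

For $v\in\mathcal A$ and $\tau=(\tau_1,\dots,\tau_d)$ put
$$y(\tau):=(y_*^1+\tau_1v^1,\dots,y_*^d+\tau_dv^d).$$
With $\tau^I:=\prod_{j\in I}\tau_j$, multilinearity gives expansions
$$T(y(\tau))=\sum_{I\subset[d]}\tau^I\,T_I(v),\qquad
T_{\alpha_u}(y(\tau))=\sum_{I\subset[d]}\tau^I\,B_{u,I}(v).$$
Here $T_I$ and $B_{u,I}$ are internal $\HH$-valued multilinear functions of $(v^j)_{j\in I}$. Note that $T_{[d]}=T$ and $B_{u,\emptyset}=T_{\alpha_u}(y_*)$.

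\begin{lemma}[The pivot relations]\label{lemma:relations}
For each $v\in\mathcal A$ there is a unique family of elements $K_{u,J}(v)\in F$, indexed by $u\in[s]$ and $\emptyset\ne J\subset[d]$, such that for all nonempty $I\subset[d]$,
\begin{equation}\label{eqn:relations}
T_I(v)\equiv\sum_{u=1}^s\ \sum_{\emptyset\ne J\subset I}K_{u,J}(v)\,B_{u,I\setminus J}(v).
\end{equation}
Moreover, $K_{u,I}(v)$ depends only on $(v^j)_{j\in I}$. It is additive in each of these vectors: if $v,v',v''\in\mathcal A$ agree outside a coordinate $j\in I$ and $v^j=v'^j+v''^j$, then
$$K_{u,I}(v)=K_{u,I}(v')+K_{u,I}(v'').$$
\end{lemma}

\begin{proof}
The sequence $p_1,\dots,p_t,v$ is a frame of short points. By Lemma \ref{lemma:rank}, the matrix with columns $T_\alpha(y(\tau))$ has rank at most $s$ over $F(\tau)$. Its columns $\alpha_1,\dots,\alpha_s$ are independent at $\tau=0$. By Cramer's rule, the column $\alpha=(0,\dots,0)$ can be written as
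$$T(y(\tau))\equiv\sum_{u=1}^s\kappa_u(\tau)\,T_{\alpha_u}(y(\tau)),$$
where the $\kappa_u\in F(\tau)$ are regular at $0$. Since $T(y_*)\equiv0$ and the pivots are independent, $\kappa_u(0)=0$. Let $K_{u,J}(v)$ be the coefficient of $\tau^J$ in the power series of $\kappa_u$. Comparing coefficients of $\tau^I$ gives \eqref{eqn:relations}.

For the remaining claims, rewrite \eqref{eqn:relations} as
$$\sum_uK_{u,I}(v)B_{u,\emptyset}\equiv T_I(v)-\sum_u\sum_{\emptyset\ne J\subsetneq I}K_{u,J}(v)B_{u,I\setminus J}(v),$$
and induct on $|I|$. The $B_{u,\emptyset}$ are independent, so the right side determines the $K_{u,I}(v)$. By induction, the right side depends only on $(v^j)_{j\in I}$. It is additive in $v^j$, because in each product one factor is additive in $v^j$ and the other does not depend on $v^j$. The same therefore holds for each $K_{u,I}$.
\end{proof}

\medskip
{\it Uniform bounds.} For a standard integer $c\ge1$, let $\mathcal A_c$ be the set of $v\in\mathcal A$ for which there are rationals of height at most $n^c$ that solve all the relations \eqref{eqn:relations} up to errors of norm at most $n^c$. These sets are internal and increasing, and they cover $\mathcal A$ by Lemma \ref{lemma:relations}. By saturation, $\mathcal A=\mathcal A_c$ for some standard $c$.

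By uniqueness, such a solution coincides with $(K_{u,J}(v))$. Hence each $K_{u,J}$ is an \emph{internal} function on $\mathcal A$, and all its values have height at most $n^c$.

For a tuple $(i_j)_{j\in J}$ of distinct elements of $\Omega'$, let $k'_{u,J}(i_J)$ be the value of $K_{u,J}$ when $v^j=e_{i_j}$ for $j\in J$. As $K_{u,J}$ is internal and additive, internal induction on the sizes of the supports gives
$$K_{u,J}(v)=\sum_{i_J\in\prod_{j\in J}\supp(v^j)}k'_{u,J}(i_J)\qquad(v\in\mathcal A).$$
Thus Lemma \ref{lemma:denominator} applies with $q=|J|$, $X=n^c$ and $R=\log^2n$. The values of $k'_{u,J}$ have a common denominator $D_{u,J}\le n^{c(d+1)^d}$.

\medskip
{\it Conclusion.} Put $E:=[n]\setminus\Omega'$. Then $|E|\le n^\ep/2+O(\log^2n)\le n^\ep$. Define
$$k_{u,J}:=D_{u,J}\,k'_{u,J},\qquad
b_{u,J}(i_{J^c}):=D_{u,J}^{-1}\,B_{u,J^c}\big((e_{i_j})_{j\in J^c}\big),$$
and extend $k_{u,J}$ by zero to all other tuples. These arrays are internal, and $k_{u,J}$ takes integer values of size at most $n^{c+c(d+1)^d}$.

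For distinct $i_1,\dots,i_d\notin E$, the point $v=(e_{i_1},\dots,e_{i_d})$ is admissible and $T(v)=a(i)$. The relation \eqref{eqn:relations} with $I=[d]$ now reads
$$\Big\|a(i)-\sum_{u,J}k_{u,J}(i_J)\,b_{u,J}(i_{J^c})\Big\|\le n^c .$$
The sum has at most $2^ds\le(2t)^d$ terms. This is the conclusion of the theorem with a standard $A$, which is the desired contradiction. \qed

\section{Proof of Theorem \ref{theorem:cells} and Theorem \ref{theorem:main}}\label{section:completion}

\begin{proof}[Proof of Theorem \ref{theorem:cells}]
We may assume that $f$ is multilinear, and we induct on $d$. If $\P(\|f\|\le\beta)\le n^{-C}$, the empty family works, so assume otherwise. If $d=0$, then $f$ is a constant of norm at most $\beta$. We take the whole cube as the only cell, with $r=0$.

Let $d\ge1$. Apply Theorem \ref{theorem:coefficients} with $\ep/2$ in place of $\ep$, and call its constant $A_1$. Write $x=(\omega,y)$, where $\omega$ consists of the coordinates in $E$ and $y$ of the remaining $n'\ge n/2$ coordinates. Define
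$$G_u(y):=\sum_{i_{J_u}}k_u(i_{J_u})\prod_{j\in J_u}y_{i_j},\qquad
H_u(y):=\frac1{d!}\sum_{i_{J_u^c}}b_u(i_{J_u^c})\prod_{j\in J_u^c}y_{i_j},$$
where the sums run over tuples of distinct indices outside $E$. Each $G_u$ has integer coefficients, and $|G_u(y)|\le n^{A_1+d}$ on the cube. So the vector $G(y)=(G_u(y))_{u\le r}$ takes at most $n^{A_2}$ values, for some constant $A_2$.

Fix $\omega$ and a value $c=(c_u)$ of $G$. Reduce the polynomial
$$f(\omega,y)-\sum_{u=1}^r\big(G_u(y)-c_u\big)H_u(y)$$
by the relations $y_i^2=1$. Since $J_u\ne\emptyset$, the terms $c_uH_u$ have degree less than $d$. So do the terms of $G_uH_u$ with a repeated index. Hence the coefficient of a monomial of degree $d$ is the average, over the $d!$ orderings $i$ of its indices, of
$$a(i)-\sum_uk_u(i_{J_u})b_u(i_{J_u^c}).$$
By \eqref{eqn:decomposition}, this coefficient has norm at most $n^{A_1}\beta$. Let $f_{\omega,c}$ be the part of the reduced polynomial of degree at most $d-1$. Then for all $y$ in the cube,
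\begin{equation}\label{eqn:lower}
\Big\|f(\omega,y)-\sum_u\big(G_u(y)-c_u\big)H_u(y)-f_{\omega,c}(y)\Big\|\le n^{A_1+d}\beta.
\end{equation}
In particular, if $\|f(\omega,y)\|\le\beta$ and $G(y)=c$, then
$$\|f_{\omega,c}(y)\|\le\beta':=2n^{A_1+d}\beta.$$

Apply the induction hypothesis to $f_{\omega,c}$, with $\beta'$, $2(C+A_2)$ and $\ep/2$ in place of $\beta$, $C$ and $\ep$. We obtain a constant $A_3$, independent of $\omega$ and $c$, and a family $\mathcal C_{\omega,c}$ of cells in the variables $y$. Let $\mathcal C$ consist of all the cells
$$\Gamma=\{(\omega,y):\ y\in\Gamma',\ G(y)-c=0\},\qquad Q_\Gamma=\{\omega\}\times Q_{\Gamma'},$$
as $\omega$, $c$ and $\Gamma'\in\mathcal C_{\omega,c}$ vary. We check the required properties, with $A$ large in terms of $d,A_1,A_2,A_3$.
\begin{itemize}
\item The cells are pairwise disjoint, because a point determines $\omega$ and $c$, and then $\Gamma'$.

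\item Each $Q_\Gamma$ has at most $2n^{\ep/2}\le n^\ep$ fixed coordinates. Each $\Gamma$ is defined by at most $A_1+A_3$ integer polynomials with coefficients of size $n^{O(1)}$.

\item By \eqref{eqn:lower}, $\Gamma$ explains $f$ with error $n^{A_1+d}\beta+n^{A_3}\beta'\le n^A\beta$.

\item Suppose that $\|f(\omega,y)\|\le\beta$ and that $(\omega,y)$ lies in no cell. For $c=G(y)$, we then have $\|f_{\omega,c}(y)\|\le\beta'$, and $y$ lies in no cell of $\mathcal C_{\omega,c}$. For each $\omega$, this happens with probability at most $n^{A_2}(n')^{-2(C+A_2)}\le n^{-C}$.

\item Summing over $c$ and averaging over $\omega$ gives $\sum_{\Gamma}\P(Q_\Gamma)\le n^{A_2+A_3}$.
\end{itemize}
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Apply Theorem \ref{theorem:cells} with $C+1$ in place of $C$, and call its constant $A_0$. The cells cover a set of measure at least $n^{-C}-n^{-C-1}\ge n^{-C-1}$, while $\sum_\Gamma\P(Q_\Gamma)\le n^{A_0}$. So some cell satisfies
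$$\P(\Gamma)\ge n^{-A_0-C-1}\,\P(Q_\Gamma).$$
The subcube $Q_\Gamma$ and the polynomials attached to this cell have the required properties, with $A=A_0+C+1$.
\end{proof}

\begin{thebibliography}{JKSW}

\bibitem[CM]{CM} A. Cohen and G. Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, Duke Math. J. 172 (2023).

\bibitem[C]{C} K. Costello, \emph{Bilinear and quadratic variants on the Littlewood-Offord problem}, Israel J. Math. 194 (2013).

\bibitem[CTV]{CTV} K. Costello, T. Tao and V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).

\bibitem[E]{E} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945).

\bibitem[GoK]{GoK} W. T. Gowers and T. Karam, \emph{Equidistribution of high-rank polynomials with variables restricted to subsets of $\mathbf F_p$}, arXiv:2209.04932.

\bibitem[G]{G} A. Grebennikov, \emph{Optimal bound for the polynomial Littlewood-Offord problem}, arXiv:2610.08708.

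\bibitem[GK]{GK} A. Grebennikov and M. Kwan, \emph{Geometric Littlewood-Offord problems via lattice point counting}, arXiv:2505.24699.

\bibitem[GT]{GT} B. Green and T. Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. 4 (2009).

\bibitem[H]{H} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977).

\bibitem[J]{J} O. Janzer, \emph{Polynomial bound for the partition rank vs the analytic rank of tensors}, Discrete Anal. (2020).

\bibitem[JKSW]{JKSW} Z. Jin, M. Kwan, L. Sauermann and Y. Wang, \emph{Algebraic aspects of the polynomial Littlewood-Offord problem}, arXiv:2505.23335.

\bibitem[KS1]{KS1} M. Kwan and L. Sauermann, \emph{An algebraic inverse theorem for the quadratic Littlewood-Offord problem, and an application to Ramsey graphs}, Discrete Anal. (2020).

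\bibitem[KS2]{KS2} M. Kwan and L. Sauermann, \emph{Resolution of the quadratic Littlewood-Offord problem}, arXiv:2312.13826.

\bibitem[MNV]{MNV} R. Meka, O. Nguyen and V. Vu, \emph{Anti-concentration for polynomials of independent random variables}, Theory Comput. 12 (2016).

\bibitem[M]{M} L. Mili\'cevi\'c, \emph{Polynomial bound for partition rank in terms of analytic rank}, Geom. Funct. Anal. 29 (2019).

\bibitem[N1]{N1} H. Nguyen, \emph{Inverse Littlewood-Offord problems and the singularity of random symmetric matrices}, Duke Math. J. 161 (2012).

\bibitem[N2]{N2} H. Nguyen, \emph{On the least singular value of random symmetric matrices}, Electron. J. Probab. 17 (2012).

\bibitem[NO]{NO} H. Nguyen and S. O'Rourke, \emph{On the concentration of random multilinear forms and the universality of random block matrices}, Probab. Theory Related Fields 162 (2015).

\bibitem[NV]{NV} H. Nguyen and V. Vu, \emph{Optimal inverse Littlewood-Offord theorems}, Adv. Math. 226 (2011).

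\bibitem[T]{T} T. Tao, \emph{Compactness and Contradiction}, American Mathematical Society, 2013.

\bibitem[TV]{TV} T. Tao and V. Vu, \emph{Inverse Littlewood-Offord theorems and the condition number of random discrete matrices}, Ann. of Math. 169 (2009).

\end{thebibliography}

\end{document}
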